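\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\md}{mod}
\title[Degenerating Renormalizations]{Degenerating Renormalizations and Locally Connected Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu_n$ be the modulus of the $n$-th renormalization of an infinitely renormalizable quadratic polynomial. It is proved that if the Julia set is not locally connected, then, apart from a fixed finite set of levels, $\mu_n>\eps$ for at most $C\log^2(1/\eps)$ values of $n$. The Julia set is therefore locally connected whenever $\sum\mu_n$ diverges, and in particular whenever there are {\sl a priori} complex bounds. Neither the unbranched condition nor any restriction on the combinatorics is needed. For unbranched renormalizations the count is lowered to $C\log(1/\eps)\log\log(1/\eps)$.
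\end{abstract}

\maketitle

\centerline{\bf Contents}
\medskip
\noindent 0. Introduction\\
1. Discs, Nets, and Hyperbolic Area\\
2. Renormalizations and Their Moduli\\
3. Wandering Continua\\
4. Overlapping Renormalization Domains\\
5. An Estimate at a Single Level\\
6. Nests of Renormalizations and the Area Estimate\\
7. The Local Connectivity of Infinitely Renormalizable Julia Sets

\section{Introduction}

Let $f(z)=z^2+c$ be infinitely renormalizable and let $J$ be its Julia set. Examples of Douady and Hubbard (see [MIL, SOR]) show that $J$ need not be locally connected. We ask how fast the renormalizations of $f$ must degenerate for this to happen.

Write $\mu_n$ for the supremum of the moduli of the fundamental annuli of the $n$-th renormalization. The map has {\sl a priori} complex bounds if $\limsup\mu_n>0$. Following his work with Hu on the Feigenbaum polynomial [JIH], Jiang [JI1, Theorem 16], [JI2] proved that $J$ is locally connected if $f$ has these bounds and is also unbranched, which means that definite annuli separate the critical small Julia sets from the rest of the postcritical set. Lyubich [LYU] verified the unbranched condition for maps that have bounds at all levels and satisfy the secondary limbs condition. He also observed that it can fail at a satellite level. Bounds have since been found for many types of combinatorics (see [DUD, KKL]). They are often said to imply local connectivity, but the proofs we know of all pass through the unbranched condition. Moreover, Blokh, Levin, Oversteegen and Timorin [BLOT] showed that $\mu_n\to0$ along satellite levels whose relative periods tend to infinity.

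We remove the unbranched condition and allow the moduli to tend to zero. Our main result, Theorem 5, says that if $J$ is not locally connected, then there is an $n_0$ such that
$$\#\{n\ge n_0:\ \mu_n>\eps\}\le C\log^2(1/\eps)\qquad\text{for all }0<\eps\le 1/16,$$
where $C$ is an absolute constant. Thus $J$ is locally connected if $\sum\mu_n^\alpha=\infty$ for some $\alpha>0$, or if $\mu_n\ge e^{-o(\sqrt n)}$. For the moduli of unbranched renormalizations, a lower bound $e^{-o(n/\log n)}$ is enough. We do not know whether these rates are optimal.

In \S1, we collect some hyperbolic geometry. One tool is that a puncture adds at most $2\pi$ to hyperbolic area. Its use along an orbit of disjoint sets is due to Ye [YE], who obtained in this way a new proof that there are no wandering domains. Petersen [PET] and Lim [LIM] applied Ye's method to infinitely renormalizable maps to show that certain sets have measure zero. Here it will be used to control diameters.

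In \S2, we review renormalization. In \S3, a theorem of Levin [LEV] reduces the problem to excluding a wandering continuum $X$. As in [JI1, LYU], it is enough to enclose $X$ in pullbacks of deep renormalization domains in which it has bounded hyperbolic diameter.

In \S4, we show that small Julia sets whose neighborhoods overlap deeply must touch. In \S5, this is used to obtain a first bound, $\exp(C/\eps^2)$, for the diameter of $X$ from one level of modulus $\eps$, however branched that level may be.

In \S6, we prove that passing upward through $O(\log(1/\eps))$ levels of modulus $\eps$ replaces such a bound by a constant times its square root. In \S7, we repeat this $O(\log(1/\eps))$ times and obtain the main result.

\section{Discs, Nets, and Hyperbolic Area}

Throughout, $0<\eps\le1/2$, and $C$ is an absolute constant that may grow from one occurrence to the next. A {\em disc} is a bounded simply connected domain in $\C$, and $B(z,r)$ is a round disc. The components of a finite intersection of discs are discs, and so are the components of the preimage of a disc under a polynomial.

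If an open set $\Sigma\subset\C$ omits two points, $\rho_\Sigma$ is the density of the hyperbolic metric of curvature $-1$ on its components. We write $d_\Sigma$, $\diam_\Sigma$ and $\area_\Sigma$ for the corresponding distance, diameter and area. Without a subscript, $\dist$ and $\diam$ are Euclidean. For a disc $D$ we have $1/2\le\rho_D(z)\dist(z,\partial D)\le2$.

If $E$ is connected and $\overline E\subset D$, then $\md(D,E)$ is the extremal length of the family of paths joining $\overline E$ to $\partial D$. It is the modulus of the annulus between them.

\begin{lemma}
Suppose $\md(D,E)\ge\eps$. Then
$$\diam_DE\le C/\eps\qquad\text{and}\qquad\dist(E,\partial D)\ge e^{-C/\eps}\diam E.$$
There is also a set $A(D,E)$ of at most $C/\eps$ points with the following property: if $w\in E$ and $r=\dist(w,\partial D)$, then every point of $B(w,r/2)$ is within $r/100$ of $A(D,E)$.
\end{lemma}

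\begin{proof}
The core geodesic $\gamma$ of the annulus surrounds $E$ and has length at most $\pi/\eps$ in $D$. This gives the first inequality, and the second follows by Koebe's theorem. By the isoperimetric inequality, $\gamma$ encloses hyperbolic area at most $\pi/\eps$. So the hyperbolic $3$-neighborhood of $E$ has area at most $C/\eps$. Take for $A(D,E)$ a maximal hyperbolically $\eta$-separated subset of the $2$-neighborhood of $E$, with $\eta$ a small absolute constant.
\end{proof}

We call $A(D,E)$ the {\em net} of $E$ in $D$.

\begin{lemma}
If $\Omega'\subset\Omega$ are discs and $x,y\in\Omega'$, then
$$d_\Omega(x,y)^2\le\area_\Omega(\Omega')\,d_{\Omega'}(x,y).$$
\end{lemma}

\begin{proof}
Let $L=d_{\Omega'}(x,y)$. Map the strip $|\operatorname{Im}w|<\pi/2$ conformally onto $\Omega'$ by $g$, with $g(0)=x$ and $g(L)=y$. Put $\lambda=(\rho_\Omega\circ g)|g'|$. The function $\lambda^2$ is subharmonic, and its integral over the strip is $\area_\Omega(\Omega')$. The mean value inequality on unit discs gives $\int_0^L\lambda^2\le(2/\pi)\area_\Omega(\Omega')$. Since $d_\Omega(x,y)\le\int_0^L\lambda$, the Cauchy--Schwarz inequality finishes the proof.
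\end{proof}

The next lemma is the principle behind [YE].

\begin{lemma}
For $c\in\Sigma$, the integral of $\rho_{\Sigma\setminus\{c\}}^2-\rho_\Sigma^2\ge0$ over $\Sigma$ is at most $2\pi$.
\end{lemma}

\begin{proof}
If $\C\setminus\Sigma$ is finite, the integral is $2\pi$ by the Gauss--Bonnet formula. In general, take increasing finite subsets of $\C\setminus\Sigma$ with dense union. The corresponding densities converge pointwise, and Fatou's lemma applies.
\end{proof}

Put $\psi(x,y)=x(1+|\log(x/y)|)$. This function increases with $x$. It decreases in $y$ for $y\le x$ and increases for $y\ge x$. It changes by a bounded factor when $x$ and $y$ do. The following estimate is due to Beardon and Pommerenke.

\begin{theorem}[{[BEP]}]
Let $z\in\Sigma$. For all distinct $a,b\in\C\setminus\Sigma$,
$$\rho_\Sigma(z)\,\psi(|z-a|,|a-b|)\ge1/C.$$
There are distinct $a,b\in\partial\Sigma$, with $|z-a|=\dist(z,\partial\Sigma)$, for which the left side is at most $C$.
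\end{theorem}

\begin{lemma}
Let the pairs $(D_i,E_i)$, $0\le i\le m$, be as in Lemma 1, and let the finite set $A$ contain all their nets. Let $Y\subset E_1\cup\dots\cup E_m$ be closed and let $\Sigma=D_0\setminus Y$. Then
$$\rho_\Sigma\le C\rho_{\C\setminus A}\qquad\text{on }E_0\setminus(A\cup D_1\cup\dots\cup D_m).$$
\end{lemma}

\begin{proof}
Fix $z$ in this set, and take $a,b$ from the second part of Theorem 1. Let $x=|z-a|$ and $y=|a-b|$. By the first part, it is enough to find distinct $a',b'\in A$ with $\psi(|z-a'|,|a'-b'|)\le C\psi(x,y)$.

For $w\in E_i$ and $r_w=\dist(w,\partial D_i)$, the net contains a {\em near point}, within $r_w/100$ of $w$, and a {\em far point}, at distance between $0.48r_w$ and $0.51r_w$ from $w$. We regard $z$ as a point of $E_0$, and points of $Y$ as points of some $E_i$ with $i\ge1$.

If $x\ge r_z/10$, take the near and far points of $z$. Otherwise $a\in Y$, and $r_a\le x$ because $z\notin D_i$ for $i\ge1$. If $b\notin Y$, then $y\ge0.9r_z$. Take the near point of $a$ and the far point of $z$; their distance lies between $x$ and $y$.

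Finally let $b\in Y$, so that $r_b\le x+y$. Put $r=\max(r_a,r_b)$. If $r\le10y$, take the near points of $a$ and $b$. If $r>10y$, then $y<r\le2x$. In this case take the near and far points of whichever of $a,b$ realizes $r$. They give a value at most $C\psi(x,r)\le C\psi(x,y)$.
\end{proof}

\section{Renormalizations and Their Moduli}

A quadratic-like map [DOH] is a proper holomorphic map $U\to V$ of degree two between discs with $\overline U\subset V$. From now on $f(z)=z^2+c$ is infinitely renormalizable, and $P$ is the closure of $\{f^k(0):k\ge1\}$. Let $p_1<p_2<\cdots$ be the periods of its simple renormalizations in the sense of McMullen [MCM], and put $p_0=1$. These are the renormalizations produced by the Yoccoz puzzle in [JI1].

A {\em renormalization $(U,V)$ of level $n\ge1$} is a quadratic-like restriction $f^{p_n}:U\to V$ with $0\in U$ and connected Julia set $K_n$. The {\em small Julia sets} of level $n$ are
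$$K_{n,j}=f^{p_n-j}(K_n),\qquad 0\le j<p_n.$$
The index $j$ is read modulo $p_n$. Note that $f(K_{n,j})=K_{n,j-1}$. We use the following standard facts; see [MCM, Chapters 7 and 8], [JI1, MIL] and [LYU, Part II].

\smallskip
\noindent{\bf (R1)} All cycles are repelling. The filled-in Julia set is connected and has no interior, so it equals $J$. The set $P\subset J$ contains no periodic or preperiodic point.

\smallskip
\noindent{\bf (R2)} $K_n$ does not depend on $(U,V)$, $K_{n+1}\subset K_n$, and $p_n$ divides $p_{n+1}$.

\smallskip
\noindent{\bf (R3)} Two different small Julia sets of level $n$ have at most one common point. Such a point is fixed by $f^{p_n}$ and lies in no small Julia set of level $n+1$.

\smallskip
\noindent{\bf (R4)} $K_n$ is the intersection of a decreasing sequence of closed puzzle pieces $\Pi$. They are compact, and every point of $J\cap\partial\Pi$ is periodic or preperiodic.
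\smallskip

By (R3), if $K_{n,i}$ meets $K_{n,j}$, then $i\equiv j\pmod{p_{n-1}}$. By (R1) and (R3), $P$ is the disjoint union of the sets $P\cap K_{n,j}$. In particular, $f^k(0)\in K_n$ only if $p_n$ divides $k$.

\begin{definition}
The {\em modulus} $\mu_n$ is the supremum of $\md(V,U)$ over all renormalizations of level $n$. A renormalization is {\em unbranched} if $V\cap P\subset K_n$. The supremum over the unbranched ones is denoted by $\nu_n$.
\end{definition}

Fix $(U,V)$ of level $n$, and abbreviate $p=p_n$, $F=f^p$, $K=K_n$ and $K_j=K_{n,j}$. A {\em pullback of $U$ of order $k$} is a component of $f^{-k}(U)$. For $t\ge0$, let $V(t)$ be the component of $f^{-t}(V)$ containing $K_{n,t}$. For $0\le j<p$ and $u\ge0$ put
$$V_j^u=V(j+up),\qquad V_j=V_j^0,\qquad V^u=V_0^u.$$
Thus $V^1=U$. For $0<j<p$, the set $f^{-1}(V_{j-1}^u)$ is the disjoint union of $V_j^u$ and $-V_j^u$, and both are mapped conformally. Also $f^{-1}(V_{p-1}^u)=V^{u+1}$.

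The map $F:V_j^{u+1}\to V_j^u$ is quadratic-like, with Julia set $K_j$ and modulus $2^{-u}\md(V,U)$. Its critical point $\zeta_j\in K_j$ satisfies $f^j(\zeta_j)=0$. Hence $\zeta_j\notin U$ for $0<j<p$, and it follows that
\begin{equation}
\text{the components of } U\setminus(K_1\cup\dots\cup K_{p-1})\text{ are discs.}
\end{equation}
Finally, $J\not\subset V$. Otherwise $V$ would contain all critical values of $F$, and $F:U\to V$ would have degree $2^p$.

\begin{lemma}
If $\md(V,U)\ge\eps$, then for all $j$ and $u$,
$$\dist(V_j^{u+1},\partial V_j^u)\ge e^{-C(u+1)/\eps}\diam V_j^{u+1}.$$
\end{lemma}

\begin{proof}
Let $g_u$ be the left side and let $\ell_u=\diam V_j^u$. Lemma 1 gives the cases $u=0,1$. Write $F=F(\zeta_j)+\theta^2$ with $\theta$ univalent on $V_j^1$, and put $\lambda=|\theta'(\zeta_j)|$. By Lemma 1 and Koebe's theorem, the difference quotients of $\theta$ on $\overline{V_j^2}$ have absolute value between $\lambda/\Lambda$ and $\lambda\Lambda$, where $\Lambda=e^{C/\eps}$.

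Let $u\ge2$ and suppose $g_u\le\ell_{u+1}$. Applying $F$ to two points that realize $g_u$ gives $g_{u-1}\le3\Lambda^2\lambda^2g_u\ell_{u+1}$. Also $\ell_u\ge\Lambda^{-2}\lambda^2\ell_{u+1}^2/4$. So in every case
$$\frac{g_u}{\ell_{u+1}}\ge\min\Big(1,\frac{g_{u-1}}{12\Lambda^4\ell_u}\Big),$$
and the lemma follows by induction.
\end{proof}

\section{Wandering Continua}

A {\em wandering continuum} is a compact connected set $X\subset J$, with more than one point, whose images $X_k=f^k(X)$, $k\ge0$, are pairwise disjoint. These images contain no periodic or preperiodic points. By (R1), the following result of Levin applies to $f$.

\begin{theorem}[{[LEV]}]
Suppose a quadratic polynomial has a connected Julia set and no attracting or neutral cycle. Then the Julia set is locally connected if and only if it contains no wandering continuum.
\end{theorem}

In the rest of this section $X$ is a wandering continuum. The arguments are variants of those in [JI1, LYU].

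\begin{lemma}
For every $L$ there is a $k_0$ with the following property. If $\Omega\supset X$ is a disc and $\diam_\Omega X\le L$, then $f^k(\Omega)\supset J$ for all $k\ge k_0$.
\end{lemma}

\begin{proof}
Fix $x\in X$. By Koebe's theorem $\Omega\supset B(x,r)$, where $r>0$ depends only on $L$ and $\diam X$. All high iterates of $B(x,r)$ cover $J$.
\end{proof}

\begin{lemma}
For every $n$ there is a $k$ with $X_k\subset K_n$.
\end{lemma}

\begin{proof}
We first show that $\dist(X_k,P)\to0$. If not, a subsequence of the $X_k$ has a Hausdorff limit contained in $J\setminus P$. This limit is connected, and by (R1) it does not separate the plane. So it lies in a disc $D$ disjoint from $P$. Along the subsequence $\diam_DX_k$ is eventually bounded, and $f^k$ maps a disc containing $X$ conformally onto $D$. This contradicts Lemma 6.

Choose $z_k\in X_k$ with $\dist(z_k,P)\to0$. Choose a piece $\Pi\subset U$ as in (R4), disjoint from the compact set $P\setminus K$. Then $P\cap K$ lies in the interior of $\Pi$, and any $X_k$ that meets $\Pi$ is contained in it. For large $k$, one of $z_k,\dots,f^{p-1}(z_k)$ lies in $\Pi$. So $X_k\subset\Pi$ for arbitrarily large $k$.

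If $k$ is large and $X_k\subset\Pi$, then $z_k$ is close to $P\cap K$. Hence $F(z_k)\in\Pi$ and $X_{k+p}\subset\Pi$. By induction $X_k$ never leaves $U$ under $F$, so $X_k\subset K$.
\end{proof}

The least such $k$ is the {\em landing time} of $X$ at level $n$.

\begin{lemma}
Let $k$ be the landing time, let $\Omega\supset X$ be the pullback of $U$ of order $k$, and let $Y=P\setminus K$. Then $f^k:\Omega\setminus f^{-k}(Y)\to U\setminus Y$ is an unbranched covering. In particular, if $Q$ is a disc and $X_k\subset Q\subset U\setminus Y$, then the component of $f^{-k}(Q)$ containing $X$ lies in $\Omega$ and is mapped conformally onto $Q$.
\end{lemma}

\begin{proof}
A critical value of $f^k|\Omega$ has the form $f^{k-\tau}(0)$, with $\tau<k$ and $0\in f^\tau(\Omega)$. Suppose it lies in $K$. Then $k-\tau=mp$ and $f^\tau(\Omega)=V^{m+1}$. Since $X_\tau\subset V^{m+1}$ and $F^m(X_\tau)\subset K$, we get $X_\tau\subset K$. This contradicts the choice of $k$.
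\end{proof}

\section{Overlapping Renormalization Domains}

The next lemma is a quantitative counterpart of (R3). It defines an integer $s=s(\eps)$, with $3\le s$ and $1/\eps\le s\le C/\eps$, that will be used in the rest of the paper.

\begin{lemma}
Let $(U,V)$ and $(U',V')$ be renormalizations of levels $n\ge n'$, both of modulus at least $\eps$. Let $0\le t<p_n$ and $0\le t'<p_{n'}$, with $t\not\equiv t'\pmod{p_{n'}}$. Put
$$S^u=V(t+up_n),\qquad T^u=V'(t'+up_n).$$
If $u\ge0$ and $z\in S^{s+u}\cap T^{s+u}$, then the component of $S^u\cap T^u$ containing $z$ meets $K_{n,t}\cap K_{n',t'}$.
\end{lemma}

\begin{proof}
Let $F=f^{p_n}$. The critical points of $F$ in $S^1$ lie in $K_{n,t}$, and those in $T^1$ lie in $K_{n',t'}$. By (R3), a common point of these two sets is periodic, which no critical point of $F$ is. So $F$ has no critical point in $S^1\cap T^1$.

Suppose a component of $S^0\cap T^0$ contains a point $w\in S^1\cap T^1$. Then it contains the round disc about $w$ of radius $\min(\dist(w,\partial S^0),\dist(w,\partial T^0))$, and hence a point of $A(S^0,S^1)\cup A(T^0,T^1)$. So there are at most $C/\eps$ such components. We take $s$ larger than this bound.

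Let $G_i$ be the component of $S^0\cap T^0$ containing $F^i(z)$. For $i<s+u$, the component of $F^{-1}(G_{i+1})$ containing $F^i(z)$ lies in $S^1\cap T^1$. So it has compact closure in $G_i$ and is mapped conformally onto $G_{i+1}$. Call the inverse map $\varphi_i$.

By the choice of $s$, we have $G_i=G_{i'}$ for some $u\le i<i'<u+s$. The map $\varphi_i\circ\dots\circ\varphi_{i'-1}$ sends $G_i$ into a compact subset of itself, so it has a fixed point $y$. The connected set $\varphi_0\circ\dots\circ\varphi_{i-1}(G_i)$ lies in $S^u\cap T^u$. It contains $z$ and the image of $y$. The $F$-orbit of the latter point never leaves $S^1\cap T^1$, so that point lies in both small Julia sets.
\end{proof}

\begin{lemma}
In the setting of Lemma 9 the following hold.

\noindent{\bf (1)} With $p=p_n$, the map $f$ is injective on $\cG=V_1^s\cup\dots\cup V_{p-1}^s$.

\noindent{\bf (2)} If $n'<n$, $t,t'\ge(s+1)p_n$ and $t\not\equiv t'\pmod{p_{n'}}$, then $V(t)\cap V'(t')=\emptyset$.
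\end{lemma}

\begin{proof}
{\bf (1)} Suppose $z\in V_i^s$ and $-z\in V_j^s$ with $0<i,j<p$. Then $z\ne0$ and $i\ne j$. By Lemma 9, the component of $V_{i-1}\cap V_{j-1}$ containing $f(z)$ contains a point $y\in K_{i-1}\cap K_{j-1}$, and $F(y)=y$. The inverse branches $V_{i-1}\to V_i$ and $V_{j-1}\to V_j$ of $f$ both send $y$ to $f^{p-1}(y)$. So they agree on this component, which gives $z=-z$, a contradiction.

{\bf (2)} Reduce $t$ modulo $p_n$ and $t'$ modulo $p_{n'}$, and form $S^u$ and $T^u$ from the residues. The two sets lie in $S^s$ and $T^s$. These are disjoint by Lemma 9, because $K_{n,t}\cap K_{n',t'}=\emptyset$ by (R3).
\end{proof}

\section{An Estimate at a Single Level}

When $V$ meets $P\setminus K$, pullbacks of $U$ can have arbitrarily large degree. The following theorem takes the place of the univalent pullback used in the unbranched case.

\begin{theorem}
Let $(U,V)$ be a renormalization of level $n$ with $\md(V,U)\ge\eps$, and let $X$ be a wandering continuum. There are intersecting pullbacks $W\supset X$ and $W'$ of $U$, of orders $k\ge k'$ with $k\equiv k'\pmod{p_{n-1}}$, such that
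$$\diam_{W\cup W'}X\le\exp(C/\eps^2).$$
\end{theorem}

\begin{proof}
In this proof, {\em controlled} means at most $\exp(C/\eps^2)$. By Lemma 7, there is a least $k$ with $X_k\subset V^{2s+2}$. Let $W\supset X$ be the pullback of $U$ of order $k$.

\smallskip
{\bf Step 1. Leaving the cycle.} Suppose $X_{k-j}\subset V_j^{2s+2}$ for all $j\le\min(k,p-1)$. Then $k<p$, since otherwise $X_{k-p}\subset V^{2s+3}$. So $W=V_k^1$ and $X\subset V_k^2$, and Lemma 1 gives the result with $W'=W$.

We may therefore assume that $X_{k-l}\subset-V_l^{2s+2}$ for some $0<l<p$ with $l\le k$. Put $k_1=k-l$ and $N_u=-V_l^u$. Then $f^l$ maps $N_u$ conformally onto $V^u$, and $0\notin N_u$. By Lemma 10(1),
\begin{equation}
N_s\cap\cG=\emptyset,\qquad\text{and hence}\qquad N_s\cap P\subset K.
\end{equation}
If $N_{2s+1}$ misses $K$, it pulls back conformally to a disc in $W$ containing $X$. Since $\md(N_{2s+1},N_{2s+2})\ge2^{-2s-1}\eps$, we are again done by Lemma 1. So fix a point $v_0\in N_{2s+1}\cap K$.

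The map $f$ sends $N_u\cap V^{u+1}$ conformally onto $V_{l-1}^u\cap V_{p-1}^u$. Apply Lemma 9 with $u=s$. It shows that $K_{l-1}$ meets $K_{p-1}$, so $p_{n-1}$ divides $l$. As these sets have only one common point, it also shows that $N_{2s}\cap V^{2s+1}$ lies in a single component $G$ of $N_s\cap V^{s+1}$.

Let $N$ be the component of $N_s\setminus(K\setminus G)$ containing the connected set $N_{2s}\cup G$. The continuum $K$ meets $G$, so every component of $K\setminus G$ meets $K\cap\partial G$, which lies in $\partial N_s$. Therefore $N$ is a disc. By (2),
\begin{equation}
N\cap P\subset N\cap K\subset G.
\end{equation}

\smallskip
{\bf Step 2. The earliest contact with $K$.} For $0\le\tau\le k_1$, let $W_\tau$ be the component of $f^{-(k_1-\tau)}(N)$ containing $X_\tau$. Then $W_0\subset W$. Let $t\ge0$ be the largest integer such that $k'=k_1-tp\ge0$ and $W_{k'}$ meets $K$. If $0\in W_\tau$, then $p$ divides $k_1-\tau$ by (3), and so $\tau\ge k'$. Thus $f^{k'}:W_0\to W_{k'}$ is conformal.

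Put $Z=W_{k'}\cap F^{-t}(G)$, and let $Z_0$ be its preimage in $W_0$. By (3), the disc $G$ contains all critical values of $F^t:W_{k'}\to N$. So $Z$ is connected, by the Riemann--Hurwitz formula. It contains $K\cap W_{k'}$, and therefore
$$Z\subset V^{t+s+1}.$$

\smallskip
{\bf Step 3. Joining $X$ to $Z_0$.} Let $x\in X$. The geodesic of $N_{2s}$ from $f^{k_1}(x)$ to $v_0$ has controlled length, by Lemma 1. Let $\gamma$ be its initial arc up to the first point of $\overline{V^{2s+2}}$. This arc ends in $G$, and it may be a single point. If it is not, then for $z\in\gamma$ we have $z\notin V^{2s+2}$, so $\diam K/\dist(z,K)$ is controlled by Lemma 5. Also
$$\dist(z,\partial N_{2s})\le|z|\le\dist(z,K)+\diam K.$$
Put $\delta(z)=\min(\dist(z,K),\dist(z,\partial N_{2s}))$. It follows that
$$I=\int_\gamma\frac{|dz|}{\delta(z)}$$
is controlled. The discs $B(z,\delta(z))$ lie in $N$ and miss $K\cup P$, so all their pullbacks are conformal. Hence $\gamma$ lifts to a path from $x$ to $Z_0$ whose length in $W_0$ is at most $2I$.

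\smallskip
{\bf Step 4. The integer $t$ is controlled.} Since $k'<k$, we can choose $x\in X$ with $f^{k'}(x)\notin V^{2s+2}$. Lift the corresponding $\gamma$ by $F^t$, starting at $f^{k'}(x)$. The lift ends in $Z\subset V^{t+1}$. So for each $u$ with $2s+2\le u\le t$ it contains an arc $\eta_u$ that crosses $V^u\setminus\overline{V^{u+1}}$, and these arcs have disjoint interiors.

The path $F^u(\eta_u)$ joins $\partial U$ to $\partial V$. By Lemma 1, its length in the metric $|dz|/\dist(z,K)$ is at least
$$\log\Big(1+\frac{\dist(U,\partial V)}{\diam U}\Big)\ge e^{-C/\eps}.$$
An inverse branch $\chi$ of $F^{t-u}$ on $B(z,\delta(z))$ omits $K$. So Koebe's theorem gives $|\chi'(z)|\delta(z)\le4\dist(\chi(z),K)$. Thus each $\eta_u$ contributes at least $e^{-C/\eps}/4$ to $I$, and $t\le2s+1+4e^{C/\eps}I$.

\smallskip
{\bf Step 5. The diameter of $Z$.} By (2), $Z$ misses $K_1\cup\dots\cup K_{p-1}$. Let $Q$ be the disc in (1) that contains $Z$. We show that $\diam_QZ$ is controlled.

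Let $\ell=\diam V^{s+1}$. If $0<j<p$ and one of $K_j$, $V_j^{s+1}$ meets $V^2$, then that set has diameter at least $e^{-C/\eps}\ell$, because it contains $\zeta_j\notin V^1$. So Lemma 5 provides an $r>0$, with $\ell/r$ controlled, such that for all $w\in V^{s+1}$ and $0<j<p$:

\smallskip
{\bf (i)} $B(w,2r)\subset V^s$;

{\bf (ii)} if $w\in V_j^{s+1}$, then $B(w,2r)\subset V_j^s$;

{\bf (iii)} if $w\notin V_j^{s+2}$, then $B(w,2r)\cap K_j=\emptyset$.
\smallskip

By Lemma 10(1), $F$ is injective on $\cG\cap U$. Let $\varphi$ be the inverse of this restriction. For $z\in Z$, let $m=m(z)$ be the least integer such that $w=F^m(z)$ lies in none of $V_1^{s+2},\dots,V_{p-1}^{s+2}$. By (2) we have $m\le t$, and so $w\in V^{s+1}$.

We claim that $\varphi^m$ is defined on $B(w,2r)$. Suppose $m\ge1$. Then $w\in V_j^{s+1}$ for some $j>0$. By (i), (ii) and Lemma 9, $B(w,2r)$ lies in $V_j^s$ and in the component $H$ of $V\cap V_j$ that contains the fixed point in $K\cap K_j$. As in the proof of Lemma 9, $F$ has an inverse branch $H\to H\cap U\cap V_j^1$ that fixes this point. It maps $H\cap V_j^s$ into itself and into $\cG\cap U$, so it agrees there with $\varphi$. This proves the claim.

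The points $z,\dots,F^{m-1}(z)$ lie in $\cG\cap U$, so $z=\varphi^m(w)$. By (i) and (iii), $\varphi^m(B(w,2r))\subset Q$. Hence $\varphi^m(B(w,r))$ has diameter at most $2\log3$ in $Q$. For each $m\le t$, let $w$ run through a maximal $r$-separated subset of $\{F^m(z):z\in Z,\ m(z)=m\}$. The resulting open sets cover the connected set $Z$, and there are at most $C(t+1)(\ell/r)^2$ of them. So $\diam_QZ$ is controlled.

\smallskip
{\bf Step 6. Pulling back $Q$.} Let $Q_0$ be the component of $f^{-k'}(Q)$ containing $Z_0$, and let $W'\supset Q_0$ be the pullback of $U$ of order $k'$. Suppose $0\in f^\tau(Q_0)$ for some $\tau<k'$. Since $Q\cap P\subset K$, we have $k'-\tau=mp$ and $f^\tau(Q_0)\subset V^{m+1}$. The set $f^\tau(Z_0)\subset W_\tau$ is mapped by $F^m$ onto $Z$, which meets $K$. So it meets $K$ too, contrary to the choice of $t$.

Thus $f^{k'}:Q_0\to Q$ is conformal, and $Z_0$ has controlled diameter in $W'$. Together with Step 3, this bounds the diameter of $X$ in $W\cup W'$. Finally, $k-k'=l+tp$ is divisible by $p_{n-1}$.
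\end{proof}

\section{Nests of Renormalizations and the Area Estimate}

\begin{definition}
An {\em $\eps$-nest of length $M$} is a sequence of renormalizations $(\cU_a,\cV_a)$, $1\le a\le M$, of levels $n_1<\dots<n_M$, such that $\md(\cV_a,\cU_a)\ge\eps$ and $\cV_{a+1}\subset\cV_a$.
\end{definition}

\begin{lemma}
Any $M$ renormalizations of different levels and of modulus at least $\eps$ can be restricted to form an $(\eps/M)$-nest.
\end{lemma}

\begin{proof}
Order the given renormalizations $(\cU_a',\cV_a')$ by their levels $n_a$. Let $\cV_a$ be the component of $\cV_1'\cap\dots\cap\cV_a'$ containing $K_{n_a}$. Let $\cU_a$ be the component of $f^{-p_{n_a}}(\cV_a)$ containing $K_{n_a}$. For $i\le a$ we have $\cU_a\subset\cV_i'(p_{n_a})\subset\cU_i'$. So $\overline{\cU_a}\subset\cV_a$, and $(\cU_a,\cV_a)$ is a renormalization. Every path from $\overline{\cU_a}$ to $\partial\cV_a$ joins some $\overline{\cU_i'}$ to $\partial\cV_i'$. The reciprocal of extremal length is subadditive, so $1/\md(\cV_a,\cU_a)\le M/\eps$.
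\end{proof}

Fix an $\eps$-nest and a wandering continuum $X$. Write $q_a=p_{n_a}$ and $\cK_{a,t}=K_{n_a,t}$, and define $\cV_a(t)$ as in \S2. Let $h=\lceil\log_2(s+2)\rceil$, so that $q_{a+h}\ge(s+2)q_a$. For $a<b$ we have $\cV_b(t)\subset\cV_{a+1}(t)\subset\cV_a(t)$. So Lemma 10(2) gives
\begin{equation}
\cV_b(t)\cap\cV_a(t')=\emptyset\quad\text{if }a<b,\ \ t,t'\ge(s+1)q_{a+1},\ \ t\not\equiv t'\ (\mathrm{mod}\ q_a).
\end{equation}

Let $k_a$ be the landing time of $X$ at level $n_a$, and let $\Omega_a\supset X$ be the pullback of $\cU_a$ of order $k_a$. For $a<b$ we have $k_a\le k_b$, and $q_a$ divides $k_b-k_a$ by (R3).

\begin{lemma}
If $a+h+1\le M$, then $\diam_{\Omega_a}X\le\exp(C/\eps^2)$.
\end{lemma}

\begin{proof}
Let $b=a+h+1$. The disc $\cU_b=\cV_b(q_b)$ lies in $\cU_a$, and by (4) it misses $\cK_{a,j}$ for $0<j<q_a$. Apply Theorem 3 to $(\cU_b,\cV_b)$ and the continuum $X_{k_a}\subset\cK_{a,0}$. Since $f^k(X_{k_a})\subset\cU_b$, the order $k$ is divisible by $q_a$, and hence so is $k'$. Therefore $W$ and $W'$ also miss these $\cK_{a,j}$.

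Moreover, $W\subset\cV_a(k+q_a)\subset\cV_a(k'+q_a)$. The disc $W'$ meets the last set, so it lies in it as well. Thus $W\cup W'$ is contained in one component of $\cU_a\setminus\bigcup_{0<j<q_a}\cK_{a,j}$. This component is a disc by (1), and Lemma 8 lifts it conformally into $\Omega_a$.
\end{proof}

\begin{theorem}
There is an absolute constant $C_1\ge1$ with the following property. If $d=a+3h+2\le M$, then $\Omega_d\subset\Omega_a$ and $\area_{\Omega_a}(\Omega_d)\le C_1$. Consequently,
$$(\diam_{\Omega_a}X)^2\le C_1\diam_{\Omega_d}X.$$
\end{theorem}

\begin{proof}
Put $b=a+h+1$, $b'=b+h$ and $R=q_{b'}$. Then $d=b'+h+1$ and
$$q_b\ge(s+2)q_{a+1},\qquad R\ge q_b/\eps,\qquad q_d-R\ge(s+1)q_{b'+1}.$$
We consider the $R$ times $k_a\le\tau<k_a+R$. Let $O_\tau=f^\tau(\Omega_d)$ and $t(\tau)=q_d+k_d-\tau$, so that $t(\tau)\ge q_d-R$. The disc $O_\tau$ is a component of $f^{-t(\tau)}(\cV_d)$. It contains $X_\tau\subset\cK_{a,t(\tau)}$, and therefore
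\begin{equation}
O_\tau\subset\cV_a(t(\tau)).
\end{equation}

\smallskip
{\bf Step 1. The discs $O_\tau$ are pairwise disjoint.} Suppose $O_\tau$ meets $O_{\tau'}$ with $\tau<\tau'$. Apply $f^u$, where $\tau+u=\max(\tau,k_d)$. We find that $\cV_d(t)$ meets $\cV_d(t')\subset\cV_{b'}(t')$, for some $t,t'\ge q_d-R$ with $0<t-t'<R$. This contradicts (4) for the pair $b'<d$.

In particular, at most one $O_\tau$ contains $0$. The map $f$ has degree two on that one and is conformal on all the others.

\smallskip
{\bf Step 2. The average area is bounded.} For $0\le j<q_a$, put
$$Y_j=P\setminus\cK_{a,j},\qquad\Sigma_j=\cV_a(j+q_a)\setminus Y_j.$$
Let $j(\tau)$ be the residue of $t(\tau)$ modulo $q_a$. The set $Y_j$ is covered by the sets $\cK_{b,t}$ with $q_b\le t<2q_b$ and $t\not\equiv j\pmod{q_a}$. When $j=j(\tau)$, the corresponding discs $\cV_b(t)$ miss $O_\tau$, by (4) and (5). Also $O_\tau\subset\cV_a(j+2q_a)$. In particular $O_\tau\subset\Sigma_{j(\tau)}$, and we may put
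$$\alpha_\tau=\area_{\Sigma_{j(\tau)}}(O_\tau).$$

Let $A$ be the union of the nets of all the pairs
$$\big(\cV_a(j+q_a),\cV_a(j+2q_a)\big),\ \ 0\le j<q_a,\qquad\big(\cV_b(t),\cK_{b,t}\big),\ \ q_b\le t<2q_b.$$
Each pair has modulus at least $\eps/2$, so $\#A\le Cq_b/\eps\le CR$. By Lemma 4, $\rho_{\Sigma_{j(\tau)}}\le C\rho_{\C\setminus A}$ on $O_\tau\setminus A$. The total hyperbolic area of $\C\setminus A$ is $2\pi(\#A-1)$. So Step 1 gives $\sum_\tau\alpha_\tau\le CR$, and $\alpha_\tau\le C$ for at least one $\tau$.

\smallskip
{\bf Step 3. Little area is lost along the orbit.} Note that $f(Y_j)\subset Y_{j-1}$, with indices modulo $q_a$. For $j\ne0$, the inverse of the conformal map $f:\cV_a(j+q_a)\to\cV_a(j-1+q_a)$ sends $\Sigma_{j-1}$ into $\Sigma_j$. So $\alpha_\tau\le\alpha_{\tau+1}$ when $j(\tau)\ne0$.

For $j=0$, let $\Sigma'=\Sigma_{q_a-1}\setminus\{c\}$. The full preimage $f^{-1}(\Sigma')$ lies in $\Sigma_0$ and covers $\Sigma'$. So $\rho_{\Sigma_0}\le(\rho_{\Sigma'}\circ f)|f'|$ on it. Let $\sigma$ be the measure on $\Sigma_{q_a-1}$ with density $\rho_{\Sigma'}^2-\rho_{\Sigma_{q_a-1}}^2$. Its mass is at most $2\pi$ by Lemma 3. Thus, in all cases,
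$$\alpha_\tau\le\deg(f|O_\tau)\,\big(\alpha_{\tau+1}+\sigma(O_{\tau+1})\big).$$
By Step 1, $\alpha_{k_a}\le2\alpha_\tau+4\pi$ for each of our times $\tau$. By Step 2, $\alpha_{k_a}\le C$.

\smallskip
{\bf Step 4. Returning to $X$.} The disc $O_{k_a}$ lies in $\Sigma_0=\cU_a\setminus Y_0$. By Lemma 8, $\Omega_d$ lies in $\Omega'=\Omega_a\setminus f^{-k_a}(Y_0)$ and is mapped conformally onto $O_{k_a}$, and $f^{k_a}:\Omega'\to\Sigma_0$ is a local isometry. Hence
$$\area_{\Omega_a}(\Omega_d)\le\area_{\Omega'}(\Omega_d)=\alpha_{k_a}\le C.$$
The last assertion of the theorem follows from Lemma 2.
\end{proof}

\section{The Local Connectivity of Infinitely Renormalizable Julia Sets}

We can now prove the main result.

\begin{theorem}
There is an absolute constant $C_0$ with the following property. Suppose $f$ is an infinitely renormalizable quadratic polynomial whose Julia set is not locally connected. Then there is an $n_0$ such that, for every $0<\eps\le1/16$,
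\begin{align*}
\#\{n\ge n_0:\ \mu_n>\eps\}&\le C_0\log^2(1/\eps),\\
\#\{n\ge n_0:\ \nu_n>\eps\}&\le C_0\log(1/\eps)\log\log(1/\eps).
\end{align*}
\end{theorem}

\begin{proof}
By Theorem 2 there is a wandering continuum $X$. Take $k_0$ from Lemma 6 with $L=2C_1$, and choose $n_0\ge1$ with $p_{n_0}\ge k_0$. Let $(U,V)$ be a renormalization of level $n\ge n_0$, and let $\Omega\supset X$ be a pullback of $U$ of any order $k$. Then $f^{k+p_n}(\Omega)=V$ does not contain $J$. So
\begin{equation}
\diam_\Omega X>2C_1.
\end{equation}

Suppose $\mu_n>\eps$ at $M$ different levels $n\ge n_0$. Lemma 11 gives an $\eps'$-nest of length $M$, where $\eps'=\eps/M$. Its constant $h$ satisfies $h\le C\log(1/\eps')$. Put
$$L_i=\diam_{\Omega_{1+i(3h+2)}}X.$$
If $M\ge(m+1)(3h+2)$, then Theorem 4 and Lemma 12 give
$$\frac{L_0}{C_1}\le\Big(\frac{L_m}{C_1}\Big)^{2^{-m}}\qquad\text{and}\qquad L_m\le\exp(C/\eps'^{\,2}).$$
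For a suitable $m\le C\log(1/\eps')$ these imply $L_0\le2C_1$, contrary to (6). Hence
$$M<(m+1)(3h+2)\le C\log^2(M/\eps).$$
If $M>1/\eps$, this bounds $M$ by an absolute constant. If $M\le1/\eps$, it gives $M\le C\log^2(1/\eps)$. This proves the first inequality.

For the second, start with unbranched renormalizations. Their restrictions in Lemma 11 are still unbranched. By Lemma 8, each $\Omega_a$ is then mapped conformally onto $\cU_a$, and Lemma 1 gives $L_m\le C/\eps'$. So $m\le C\log\log(1/\eps')$ is enough, and we conclude in the same way.
\end{proof}

\begin{corollary}
The Julia set of an infinitely renormalizable quadratic polynomial is locally connected in each of the following cases.

\noindent{\bf (1)} The polynomial has {\sl a priori} complex bounds.

\noindent{\bf (2)} $\sum_n\mu_n^\alpha=\infty$ for some $\alpha>0$.

\noindent{\bf (3)} $\mu_n\ge e^{-o(\sqrt n)}$ as $n\to\infty$.

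\noindent{\bf (4)} $\nu_n\ge e^{-o(n/\log n)}$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Suppose $J$ is not locally connected. By Theorem 5, $\mu_n\to0$. The same theorem shows that the decreasing rearrangements of the two sequences satisfy
$$\mu_n^*\le e^{-\kappa\sqrt n}\qquad\text{and}\qquad\nu_n^*\le e^{-\kappa n/\log n}$$
for large $n$, with an absolute constant $\kappa>0$. This excludes all four cases.
\end{proof}

\begin{remark}
Corollary 1 also holds for quadratic-like maps. Indeed, straightening [DOH] preserves local connectivity. At deep levels it is defined on the domain $U$ of every renormalization, so it decreases $\mu_n$ and $\nu_n$ by at most a bounded factor. In this form, case (1) is Theorem 16 of [JI1] without the unbranched hypothesis.
\end{remark}

\begin{remark}
Theorem 5 is a criterion in terms of moduli, and it does not establish lower bounds for them. The Douady--Hubbard examples show that some hypothesis is necessary. We have not obtained a condition that is both necessary and sufficient. In particular, we do not know whether $\bigcap_nK_n=\{0\}$ alone implies that $J$ is locally connected.
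\end{remark}

\end{document}
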